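# Periodicity implies modularity: the Nahm sums of all pairs of Dynkin diagrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Nahm sum of $C(X)\otimes C(Y)^{-1}$ is modular for every pair of Dynkin diagrams. This settles the folklore conjecture for types $ADET$ and its extension to all types by Sun and Wang. We also prove Mizuno's conjecture on periodic $T$-systems in the skew-symmetric case. The proof derives modularity from the finite order of a cluster transformation, without evaluating the sums.

## 1. Introduction

Let $q=e^{2\pi\mathrm i\tau}$ with $\tau\in\mathbb H$. Let $D=\operatorname{diag}(d_i)$ have positive integer entries, and let $A$ be a rational matrix with $AD$ symmetric and positive definite. For $\mathfrak s\subset\mathbb Z^r$ put

$$f_{\mathfrak s}(\tau)=\sum_{n\in\mathfrak s\cap\mathbb N^r}\frac{q^{n^TADn/2}}{\prod_i(q^{d_i};q^{d_i})_{n_i}}.$$

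We call a function *modular* if it is holomorphic on $\mathbb H$, meromorphic at the cusps, and invariant under a congruence subgroup.

Rosengren [R] proved nine Kanade–Russell identities modulo 12 using contour integrals and special summations. The identities modulo 9 were proved in 2026 by Mizuno [M2] and Xia [X]. Behind such results lies Nahm's question: why are these sums modular at all?

The principal conjectured family is indexed by two diagrams $X,Y$ of type $A$–$G$ or $T$. The tadpole $T_r=A_{2r}/\mathbb Z_2$ has Coxeter number $h=2r+1$. Let $C(X)$ be the Cartan matrix, and $D(X)$ the least positive integral diagonal matrix with $C(X)D(X)$ symmetric.

**Theorem 1.** *For any such $X,Y$, let*

$$A=C(X)\otimes C(Y)^{-1},\qquad D=D(X)\otimes D(Y),\qquad c=\frac{h(X)\operatorname{tr}D}{h(X)+h(Y)}.$$

*Then $q^{-c/24}f_{\mathfrak s}$ is modular for every coset $\mathfrak s$ of $(1\otimes C(Y))^T\mathbb Z^r$, and hence for $\mathfrak s=\mathbb Z^r$.*

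For types $ADET$, the statement about the full sum is a folklore conjecture originating in the physics of the 1990s. In general it is Conjecture 1.1 of [SW]. The pair $(A_1,T_1)$ gives the first Rogers–Ramanujan sum, and $(T_1,G_2)$ gives the first Kanade–Russell sum modulo 9.

**Previous results.** The survey in [SW] lists the known cases, with references. They include:

- $(A_1,T_r)$, by Andrews and Gordon, and $(A_1,C_r)$, by Bressoud;
- $(T_1,T_r)$, $(T_1,C_r)$ and $(A_1,D_r)$, by Bressoud–Ismail–Stanton and Warnaar;
- $(A_r,T_k)$, through work of Feigin–Stoyanovsky, Warnaar–Zudilin, Creutzig–Garner and others;
- $(A_1,B_r)$ and a number of individual pairs.

The simply laced pairs $(X,A_k)$ give sums of parafermionic characters [BKP]. Recent papers treat $(T_r,T_1)$ [CTW], $(T_1,D_r)$ [WW], and the modulo 9 sums and their duals [M2, X]. These proofs identify each sum with an explicit product, theta series or character. Lee [L] proved for all $ADET$ pairs that the associated Bloch group elements are torsion, but this is not known to imply modularity.

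Theorem 1 follows from Theorem 2 below, which also proves the skew-symmetric case of the modularity conjecture in [M1]. We do not determine the level of the modular functions, and we do not treat linear terms in the exponent.

**Method.** Periodicity gives an automorphism $\sigma$ of finite order of a quantum cluster algebra $\mathcal A$. Faddeev's quantum dilogarithm implements $\sigma$ by an operator $U$, as in [FG, KN]. We show that the traces $\operatorname{Tr}(aU)$, $a\in\mathcal A$, satisfy a differential equation with vanishing $p$-curvatures. They are therefore periodic in $1/\tau$. The Nahm sum is a limit of such traces, so it is periodic in both $\tau$ and $1/\tau$. Integrality of its coefficients then forces modularity.

The view of Nahm sums as traces of mutation loops comes from [CNV, KT], and the link between state integrals and $q$-series is developed in [GK]. Our use of $p$-th powers of traces is modelled on Zalesskii's argument for idempotents in group rings.

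We quote three arithmetic theorems.

**(K)** (Katz [Ka, §13].) Suppose a linear differential system over $\mathbb Q(t)$ has a fundamental solution matrix over $\mathbb F_p(t)$ for almost all $p$. Then its local monodromy at every point has finite order.

**(A)** (André; see [CDT, §2].) Let $F\in\mathbb Z[[x]]$. Suppose $\psi$ and $F\circ\psi$ are holomorphic near the closed unit disc, with $\psi(0)=0$ and $|\psi'(0)|>1$. Then $F$ is algebraic over $\mathbb Q(x)$.

**(U)** (Calegari–Dimitrov–Tang [CDT].) A weakly holomorphic modular form for a finite-index subgroup of $SL_2(\mathbb Z)$ with integral Fourier coefficients is modular for a congruence subgroup.

Throughout, $[x]_+=\max(x,0)$, inequalities between vectors are componentwise, and $\mathbf 1_i$ is the $i$-th unit vector.

## 2. Periodic loops

Let $B$ be an integer matrix indexed by a finite set $J$, with $B_{jl}d_l=-B_{lj}d_j$ for positive integers $d_j$. Let $I\subset J$ satisfy $B|_{I\times I}=0$. Let $\nu$ be a permutation of $J$ that preserves $d$ and has exactly one element of $I$ in each orbit. Write $O_i$ for the orbit of $i\in I$.

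Give $V=\bigoplus_j\mathbb Qe_j$ the skew form $\omega(e_j,e_l)=B_{jl}/d_j$, and let $L^+=\bigoplus_j\mathbb Ne_j$. For $\varepsilon\in\{\pm1\}^I$ define

$$g_\varepsilon e_j=\begin{cases}-e_{\nu j},&\nu j\in I,\\ e_{\nu j}+\sum_{i\in I}[\varepsilon_iB_{i,\nu j}]_+e_i,&\nu j\notin I.\end{cases}$$

Write $g_\pm$ for constant signs, and $g=g_+$. The data form a *loop* if $g$ preserves $\omega$. This says that mutation at $I$ reproduces $B$, relabelled by $\nu$.

Put $\mathsf C_s=g_{\varepsilon(0)}\cdots g_{\varepsilon(s-1)}$, choosing the signs recursively so that

$$n_i(s):=\varepsilon_i(s)\,\mathsf C_se_i\in L^+\qquad(i\in I).$$

This is possible because the $\mathsf C_se_j$ are $c$-vectors, which lie in $\pm L^+$ [GHKK]. The loop is *periodic* if $\nu^N=1$ and $\mathsf C_N=1$ for some $N\ge1$. By [N2], this is equivalent to periodicity of its $T$-system or $Y$-system.

Define $I\times I$ matrices $C_\pm$ and a rational number $c$ by

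$$(C_\pm)_{li}=2\delta_{li}-\sum_{j\in O_l}[\pm B_{ji}]_+,\qquad c=\frac1N\sum_{s=0}^{N-1}\ \sum_{\varepsilon_i(s)=-1}d_i,$$

and let $D=\operatorname{diag}(d_i)_{i\in I}$.

**Theorem 2.** *Consider a periodic loop with $C_\pm^T\mathbf w>0$ for some $\mathbf w>0$. Put $A=C_-^{-1}C_+$, and assume that $AD$ is symmetric and positive definite. Assume also that either*

(a) *all $d_j=1$, or*

(b) *the loop is the loop (2.1) below.*

*Then $q^{-c/24}f_{\mathfrak s}$ is modular for every coset $\mathfrak s$ of $C_-^T\mathbb Z^I$.*

Every Cartan-like $T$-datum of finite type gives a periodic loop satisfying the hypotheses on $C_\pm$ and $AD$ [M1, §5]. The $f_{\mathfrak s}$ are its partition $q$-series, and $c$ is Mizuno's dilogarithm invariant by [N1]. Thus case (a) is his conjecture for $D=1$.

### Deduction of Theorem 1

Let $I$ be the product of the two vertex sets. Put

$$M_+=(2-C(X))\otimes1,\qquad M_-=1\otimes(2-C(Y)),\qquad M=M_+-M_-.$$

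The matrices $M_\pm$ commute, and the $M_\pm D$ are symmetric.

Suppose first that $X$ and $Y$ are not both tadpoles. Then $M_\pm$ have disjoint supports. Take $J=I\sqcup I'$, let $\nu$ swap the two copies, and set

$$B=\begin{pmatrix}0&-M\\M&0\end{pmatrix},\qquad\text{so that}\qquad g_\pm=\begin{pmatrix}M_\mp&-1\\1&0\end{pmatrix}.\tag{2.1}$$

This is a loop with $C_\pm=2-M_\pm$. A tensor product of Perron vectors serves as $\mathbf w$.

Let $P_{-1}=0$, $P_0=1$ and $P_{s+1}=xP_s-P_{s-1}$. Then

$$g_\pm^s=\begin{pmatrix}P_s&-P_{s-1}\\P_{s-1}&-P_{s-2}\end{pmatrix}(M_\mp).$$

For a diagram with Coxeter number $h$, the matrix $P_s(2-C)$ is nonnegative without zero columns for $0\le s\le h-2$. It is a diagram automorphism of order at most two for $s=h-2$, and it vanishes for $s=h-1$. This restates the action of a bipartite Coxeter element on the roots [FZ]; for $T_r$ one folds $A_{2r}$.

Hence, with $h=h(Y)$ and $h'=h(X)$, the signs are all $+$ for $h$ steps and then all $-$ for $h'$ steps. The maps $-g_+^h$ and $-g_-^{h'}$ are commuting permutations of order at most two. So the loop is periodic with $N=2(h+h')$, and $c$ has the stated value.

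If both diagrams are tadpoles, $M_\pm$ share one diagonal entry, at the corner vertex $o$. Add a vertex $*$, and pull $\omega$ back along $e_*\mapsto e_o+e_{o'}$. Modify $\nu$ to act by $o\mapsto *\mapsto o'\mapsto o$. For $z=e_o+e_{o'}-e_*$, the definition gives $g_\pm z=-z$, and $g_\pm$ induce the matrices (2.1) on $V/\mathbb Qz$. So this is a loop, and it has the same sign sequence, because the projection preserves signs.

For $j\ne *$, the vector $\mathsf C_{2(h+h')}e_j$ lies in both $e_j+\mathbb Qz$ and $\pm L^+$, so it equals $e_j$. Since $z$ is also fixed, the loop is periodic. Its matrices $C_\pm$ are $2-M_\pm$ with row $o$ doubled. This leaves $A$ unchanged and refines the cosets, and case (a) applies. ∎

The rest of the paper proves Theorem 2.

## 3. The automorphism and a basis that it permutes

Let $Z$ be the radical of $V$. Embed $V$ in a rational symplectic space $(W,\omega)$ with $V^\perp=Z$, and extend $g$ to $W$ by Witt's theorem. Put

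$$\gamma_j=d_j\,\omega(e_j,\gamma),\qquad t_i\gamma=\gamma-\gamma_ie_i.$$

Then $g_\varepsilon=\big(\prod_{\varepsilon_i=-1}t_i\big)g$. Choose $f_j\in W$ with $(f_j)_l=\delta_{jl}$.

Let $\Gamma$ be the $\mathbb Z[g^{\pm1}]$-span of all $e_j$ and $f_j$. It is a lattice, because $g$ preserves lattices in $V$ and in $W/V=Z^*$. The coordinates $\gamma_j$ are integral on $\Gamma$, because $g$ preserves $\bigoplus\mathbb Zd_je_j$. Let $\Gamma^+$ be the set of $\gamma\in\Gamma$ with all $\gamma_j\ge0$.

Choose $\ell$ with $\ell\omega/2$ integral on $\Gamma$, and let $\Bbbk=\mathbb Q(Q^{1/\ell})$. Let $R\subset\Bbbk$ consist of the quotients of integer polynomials with monic denominator. Then $R$ maps to $\mathbb F_p(Q^{1/\ell})$ for every $p$. The quantum torus $\mathbb T$ has $R$-basis $x^\gamma$, $\gamma\in\Gamma$, with

$$x^\gamma x^\delta=Q^{\omega(\gamma,\delta)/2}x^{\gamma+\delta}.$$

Let $\mathbb E_i(y)=(-Q^{1/2d_i}y;Q^{1/d_i})_\infty\in R[[y]]$. For $K\subset I$ put $\mathbb E_K=\prod_{i\in K}\mathbb E_i(x^{e_i})$ and $\mathbb E_K^-=\prod_{i\in K}\mathbb E_i(x^{-e_i})$. We omit the subscript when $K=I$.

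Conjugation by $\mathbb E_i(x^{e_i})$ multiplies $x^\gamma$ on the right by $\mathbb E_i(Q^{\gamma_i/d_i}x^{e_i})/\mathbb E_i(x^{e_i})$. This factor is a polynomial if $\gamma_i\le0$, and the reciprocal of one if $\gamma_i\ge0$. On the skew field of fractions,

$$\operatorname{Ad}\mathbb E_i(x^{e_i})=\operatorname{Ad}\mathbb E_i(x^{-e_i})^{-1}\circ t_i.\tag{3.1}$$

The quantum cluster transformation of the loop is $\sigma=\operatorname{Ad}\mathbb E\circ g$.

We use the quantum dilogarithm identity [FG, Ke, KN]: if $\mathsf C_m$ permutes the $e_j$, then

$$\prod_{s=0}^{m-1}\ \prod_{i\in I}\mathbb E_i(x^{n_i(s)})^{\varepsilon_i(s)}=1,\tag{3.2}$$

with $s$ increasing from left to right. It holds for skew-symmetrizable $B$, since classical periods are quantum periods [BZ, Theorem 6.1].

By (3.1) and (3.2), $\sigma^N$ is induced by a symplectic map $u$ fixing $V$ pointwise. This $u$ commutes with $\sigma$, $\operatorname{Ad}\mathbb E$ and the $t_i$, hence with $g$. Also $(u-1)W\subset Z$, so $u^{-1/N}=1-(u-1)/N$ is symplectic. Replace $g$ by $gu^{-1/N}$, and redefine $\Gamma$ and $\ell$ accordingly. **From now on $\sigma^N=1$, and $\mathsf C_N=1$ on $W$.**

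Define

$$\kappa(z)=gz-\sum_{i\in I}[(gz)_i]_+e_i.$$

Tropicalizing $\sigma$ at $Q=1$, with $x^\gamma=e^{\omega(\gamma,z)}$, gives $\kappa^{-1}$. Hence $\kappa^N=1$.

### Linear algebra

For $u\in W$ define $\mu(u)\in\mathbb Q^I$ by $\mu(u)_l=\sum_{j\in O_l}u_j$. Expanding $\xi_j=d_j\omega(ge_j,g\xi)$ gives

$$\xi_j=-(g\xi)_{\nu j}\quad(\nu j\in I),\qquad \xi_j=(g\xi)_{\nu j}+\sum_{i\in I}[-B_{\nu j,i}]_+(g\xi)_i\quad(\nu j\notin I).$$

Thus $\mu(\xi-g\xi)=-C_-\big((g\xi)_i\big)_{i\in I}$. If $\xi-g\xi\in Z$, these formulas force all $\xi_j=0$. So $1-g$ is invertible on $W/Z$, hence on its quotient $W/V=Z^*$, hence on $W$. For $u=\xi-g\xi$ we therefore have

$$\zeta(u):=-\big((g\xi)_i\big)_{i\in I}=C_-^{-1}\mu(u),\qquad \zeta(e_i)=(1-A)\mathbf 1_i.\tag{3.3}$$

**Lemma 3.** *Let $\theta\in[0,1]^I$ and $\eta\in\mathbb R^I$, and suppose*

$$z=gz-\sum_i\big(\theta_i(gz)_i+\eta_i\big)e_i+r.$$

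*Then $|z|\le C(|\eta|+|r|)$. If $\mu(u)\ge0$, then $\omega(u,z)\le C|u|\,(|[\eta]_+|+|r|)$. The constant $C$ is independent of $\theta$. In particular, $|z|\le C|z-\kappa z|$.*

*Proof.* Suppose $r=0$. Put $\Delta_i=\theta_i(gz)_i+\eta_i$, $\Theta=\operatorname{diag}\theta$ and $t=C_-^{-T}D^{-1}\Delta$. By (3.3), $((gz)_i)_i=(1-A)\Delta$. Since $D^{-1}AD=A^T$, we obtain

$$D^{-1}\eta=\big((1-\Theta)C_-^T+\Theta C_+^T\big)t,\qquad \omega(u,z)=\omega(g\xi,gz-z)=\mu(u)\cdot t.$$

The matrix in parentheses is $2-P$ with $P\ge0$ and $P\mathbf w<2\mathbf w$. Its inverse is therefore nonnegative, which proves both bounds.

In particular, the linear map $z\mapsto z-gz+\sum\theta_i(gz)_ie_i$ is invertible, uniformly in $\theta$. The general case follows by linearity. ∎

Since $\kappa^N=1$, it follows that **$\kappa$ fixes no ray**. The rays of a closed convex cone that is not a subspace form a closed disc. By Brouwer's theorem,

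$$\text{every closed convex $\kappa$-invariant cone is a linear subspace.}\tag{3.4}$$

### Theta functions

**Proposition 4.** *There are $\vartheta_\gamma\in\mathbb T$, $\gamma\in\Gamma$, such that:*

1. *$\vartheta_\gamma$ is supported on $\gamma+L^+$, and $x^\gamma$ has coefficient $1$ in it;*
2. *$\vartheta_\gamma=x^\gamma$ for $\gamma\in\Gamma^+$;*
3. *$\sigma\vartheta_\gamma=\vartheta_{\kappa\gamma}$;*
4. *the coefficient of $\vartheta_\delta$ in the formal expansion of $\vartheta_\alpha\vartheta_\beta$ is unchanged when $\kappa$ is applied to $\alpha,\beta,\delta$.*

*Proof in case (a).* Davison and Mandel [DM, Theorems 1.1 and 1.2] construct mutation-invariant formal series satisfying 1 and 2. Those that are Laurent polynomials span an algebra. Their labels are the lattice points of a convex cone, which contains $\Gamma^+$ and is $\kappa$-invariant. This cone has interior points, so by (3.4) it is all of $W_{\mathbb R}$. Mutation invariance gives 3 and 4.

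*Proof in case (b).* We turn the formula for theta coefficients in [GHKK, §6] into a definition. Fix a linear function $\deg$ on $W$ that is $0$ on $e_i$ and $1$ on $e_{i'}$ for $i\in I$. Call a series *tame* if it has finitely many terms of degree at most $n$, for each $n$.

Call $f$ *good* if both $f$ and $\mathbb Ef\mathbb E^{-1}$ are tame. Then every $\mathbb E_Kf\mathbb E_K^{-1}$ is tame, because the factors belonging to different $i$ are coprime.

Put $\mathbb S=\mathbb E\,g(\mathbb E)\cdots g^{h-1}(\mathbb E)$. The formulas following (2.1), together with (3.2) for $m=h+h'$, give

$$\mathbb S=\mathbb E\,\mathbb S'=\mathbb S''\,\mathbb E,\qquad g(\mathbb S)=\mathbb S'\,\mathbb E^-.$$

Here $\mathbb S'$ and $\mathbb S''$ are finite products of factors $\mathbb E_i(x^n)$ with $\deg n>0$. In particular, $\mathbb S'$ is good.

For $\delta\in\Gamma$, factor $\mathbb S=\mathbb S_-\mathbb S_+$, where $\mathbb S_\pm$ has constant term $1$ and is supported on those $n\in L^+$ with $\pm\omega(n,\delta)\ge0$. This is done order by order. Define

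$$\lambda_\delta(f)=[x^\delta]\;\mathbb S_-^{-1}f\,\mathbb S_-.$$

Two such factorizations differ by a series commuting with $x^\delta$, and conjugation by that series preserves the coefficient of $x^\delta$. So $\lambda_\delta$ is well defined. Define $\lambda'_\delta$ in the same way from $g(\mathbb S)$ and $gL^+$.

By triangularity, there is a unique formal series $\vartheta_\gamma$ satisfying 1 with $\lambda_\delta(\vartheta_\gamma)=0$ for all $\delta\ne\gamma$. We may take $\mathbb S_--1$ supported on $\omega(n,\delta)<0$. For $\gamma\in\Gamma^+$ and $\delta=\gamma+n$ we have $\omega(n,\delta)\ge0$, which proves 2.

Now let $K=\{i\in I:\delta_i\ge0\}$ and $t=\prod_{i\in K}t_i$, so that $t^{-1}\delta=g\kappa^{-1}\delta$. Factor $\mathbb E_K\mathbb S'\mathbb E_K^{-1}=H_-H_+$ according to the sign of $\omega(\cdot,\delta)$. By (3.1),

$$\mathbb S=(\mathbb E_{I\setminus K}H_-)(H_+\mathbb E_K),\qquad g(\mathbb S)=\big(\mathbb E_K^-\,t^{-1}H_-\big)\big(t^{-1}H_+\,\mathbb E^-_{I\setminus K}\big).$$

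Hence, for good $f$,

$$\lambda_\delta(\mathbb Ef\mathbb E^{-1})=[x^\delta]\,H_-^{-1}\mathbb E_Kf\mathbb E_K^{-1}H_-=\lambda'_{g\kappa^{-1}\delta}(f).\tag{3.5}$$

The series $H_-^{\pm1}$ can be taken supported in the monoid generated by the support of $\mathbb E_K\mathbb S'\mathbb E_K^{-1}$. So only finitely many of the values (3.5) are nonzero in each degree.

Put $p_\delta=\mathbb E_{I\setminus K}x^\delta\mathbb E_{I\setminus K}^{-1}$. Both $p_\delta$ and $\mathbb E^{-1}p_\delta\mathbb E$ are Laurent polynomials. Among the $\lambda_\alpha(p_\delta)$ with $\deg\alpha\le\deg\delta$, the only nonzero one is $\lambda_\delta(p_\delta)=1$. We can therefore build $\vartheta_\gamma$ degree by degree, using finitely many $p_\delta$ at each step. It follows that $\mathbb E^{-1}\vartheta_\gamma\mathbb E$ is good.

By (3.5), the series $\mathbb E^{-1}\vartheta_{\kappa\gamma}\mathbb E$ and $g(\vartheta_\gamma)$ have the same values under every $\lambda'_\delta$. A nonzero difference would be detected at a $gL^+$-minimal exponent of its lowest degree. Thus

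$$g(\vartheta_\gamma)=\mathbb E^{-1}\vartheta_{\kappa\gamma}\mathbb E.$$

Suppose every $\vartheta_\gamma$ is supported in a translate of $g^{-s}L^+$, where $0\le s<h$. Since $e_i\in g^{-s}L^+$ for $i\in I$, the last identity gives the same statement for $s+1$. As $g^{-h}L^+=-L^+$, every $\vartheta_\gamma$ has finite support. This proves 3. Applying (3.5) to $f=g(\vartheta_\alpha\vartheta_\beta)$ proves 4. ∎

## 4. Algebraic traces and Frobenius

**Lemma 5.** *There is a finite set $\mathcal V$ of convex, homogeneous, rational piecewise linear functions on $W_{\mathbb R}$ with the following properties. Its members are integral on $\Gamma$, one of them is linear, and it is stable under $v\mapsto v\circ\kappa$. Moreover, with $\rho=\max_{v\in\mathcal V}v$:*

(i) *If $\vartheta_\delta$ occurs in $\vartheta_\alpha\vartheta_\beta$, then $v(\delta)\le v(\alpha)+v(\beta)$. Equality holds for exactly one $\delta$. That $\delta$ has a unit coefficient and is the same for $\vartheta_\beta\vartheta_\alpha$.*

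(ii) *For $\gamma\ne0$ and $v\in\mathcal V$, some $s$ satisfies $v(\kappa^s\gamma)<\rho(\gamma)$.*

(iii) *$\rho(\gamma)>0$ for $\gamma\ne0$.*

*Proof.* Take a small Euclidean sphere inside the open cone of functionals that are negative on all $e_j$. Let $\Xi$ be a fine finite rational approximation to it, scaled to be integral on $\Gamma$. The angle between $\gamma$ and $\kappa\gamma$ is bounded below. So, if the approximation is fine enough, no $\chi\in\Xi$ attains the maximum over $\Xi$ at both $\gamma$ and $\kappa\gamma$.

Put $\mathcal V=\{\chi\circ\kappa^s\}$. Then (ii) holds. Property (i) follows from Proposition 4, with $\kappa^s\delta=\kappa^s\alpha+\kappa^s\beta$ in the case of equality. Since $\vartheta_{\alpha+\beta}$ occurs in $\vartheta_\alpha\vartheta_\beta$, each $v$ is convex. The cone $\{\rho\le0\}$ contains no line, because $\Xi$ spans $W^*$. By (3.4) it is zero. ∎

Thus products have finite expansions, and $\mathcal A=\bigoplus R\vartheta_\gamma$ is a $\sigma$-stable subalgebra of $\mathbb T$.

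**Lemma 6.** *There is a finite set $\Gamma_0$ such that, for every $j$ prime to $N$, the $\vartheta_\gamma$ with $\gamma\in\Gamma_0$ span $\mathcal A$ modulo the elements $aa'-a'\sigma^j(a)$.*

*Proof.* Let $S(\gamma)=\{v:v(\gamma)=\rho(\gamma)\}$. Choose a rational fan on whose cones the $v$ are linear and totally ordered. By Gordan's lemma, all but finitely many $\gamma$ can be written $2\alpha+\beta'$, with $\alpha\ne0$ and $\beta'$ lattice points of one cone. Put $\beta=\alpha+\beta'$. Then $S(\beta)=S(\gamma)=:S$ and $\rho(\gamma)=\rho(\alpha)+\rho(\beta)$.

Let $\mathcal L$ be spanned by the $\vartheta_\delta$ with either $\rho(\delta)<\rho(\gamma)$, or $\rho(\delta)=\rho(\gamma)$ and $S(\delta)\subsetneq S$. Let $\alpha'=\kappa^s\alpha$. By (i), the products $\vartheta_{\alpha'}\vartheta_\beta$ and $\vartheta_\beta\vartheta_{\alpha'}$ agree up to a unit modulo $\mathcal L$, and they lie in $\mathcal L$ unless $S\subset S(\alpha')$. For $\alpha'=\alpha$ they are unit multiples of $\vartheta_\gamma$ modulo $\mathcal L$.

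The relations replace $\vartheta_{\alpha'}\vartheta_\beta$ by $\vartheta_\beta\vartheta_{\kappa^j\alpha'}$. By (ii), iteration reaches an $\alpha'$ with $S\not\subset S(\alpha')$. So $\vartheta_\gamma$ is congruent to an element of $\mathcal L$. Induct on $(\rho,|S|)$. ∎

Consider matrices whose rows and columns are indexed by finitely many copies of $\Gamma$. Say that $P$ has *type $j$* if, for some constant $C$,

$$P_{\delta\gamma}\ne0\ \Longrightarrow\ [v(\delta)]_+\le[v(\kappa^j\gamma)]_++C\quad\text{for all }v\in\mathcal V.$$

Such matrices are column-finite, and types add under multiplication. The left and right multiplications $L_a$ and $R_a$ have type $0$. The permutation matrix $\sigma$ has type $1$.

Suppose $j$ is prime to $N$ and the inequality above holds with $\delta=\gamma$. Iteration gives $[v(\gamma)]_+-[v(\kappa^s\gamma)]_+\le NC$ for all $v$ and $s$. By (ii), (iii) and homogeneity, $\gamma$ is bounded. Hence **a product of total type prime to $N$ has only finitely many closed paths of indices**. Its trace is a finite sum, and is cyclic in the usual way.

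Let a dot denote $Q\,d/dQ$, applied entrywise, and let $\bar a=N^{-1}\sum_s\sigma^sa$. Over $\Bbbk$, or over $\mathbb F_p(Q^{1/\ell})$ with $p\nmid N$, define

$$\langle a,a'\rangle=\operatorname{Tr}(L_aR_{a'}\sigma),\quad \mathsf L(a,a')=\operatorname{Tr}(\dot L_{\bar a}R_{\bar a'}\sigma),\quad \mathsf R(a,a')=\operatorname{Tr}(L_{\bar a}\dot R_{\bar a'}\sigma).$$

Conjugation by $\sigma$ shows that, in $\mathsf L$ and $\mathsf R$, it suffices to average one argument. Cyclicity shows that averaging does not change $\langle\,,\rangle$. Hence $\mathsf L+\mathsf R$ is the derivative of $\langle\,,\rangle$.

**Proposition 7.** *There are $a_1,\dots,a_n\in\mathcal A\otimes\Bbbk$ and $\mathsf M\in\operatorname{Mat}_n(\Bbbk)$ with the following properties. The functionals $\langle a_i,\cdot\rangle$ form a basis of the space of all $\langle a,\cdot\rangle$, and*

$$\mathsf L(a_i,\cdot)=\sum_l\mathsf M_{il}\langle a_l,\cdot\rangle.$$

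*The system $\dot y=\mathsf My$ has finite local monodromy at $Q=\infty$.*

*Proof.* If $H$ commutes with $P$ and $P'$, and the total type is prime to $N$, cyclicity gives

$$\operatorname{Tr}\big(H\,[P,P']^{\boldsymbol\cdot}\big)=0,\qquad \operatorname{Tr}\big(H\,(P^p)^{\boldsymbol\cdot}\big)=p\operatorname{Tr}(H\dot PP^{p-1}).\tag{4.1}$$

Take $H=R_{\bar a'}$. The first identity shows that $\mathsf L$ kills the relations of Lemma 6 with $j=1$ in its first argument. Likewise $\mathsf R$ kills those with $j=-1$ in its second argument. The pairing $\langle\,,\rangle$ kills both kinds, and so all three forms do.

Let $G$ and $G'$ be the matrices of $\langle\,,\rangle$ and $\mathsf L$ on $\Gamma_0\times\Gamma_0$. For a row vector $a$, the functionals $\langle a,\cdot\rangle$ and $\mathsf L(a,\cdot)$ are $aG$ and $\dot aG+aG'$. Put

$$\mathcal N=\{a:aG'\text{ lies in the row space of }G\}.$$

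To find the $a_i$ and $\mathsf M$, we must show $\dim\mathcal NG=\operatorname{rank}G$. Both sides are determined by ranks of fixed matrices, so it suffices to prove this modulo a large prime $p$.

For $j$ prime to $N$ put $\langle a,a'\rangle_j=\operatorname{Tr}(L_aR_{a'}\sigma^j)$. This pairing has finite rank by Lemma 6. Define $a^*$ and $a'^*$ by

$$(L_a\sigma^j)^p=L_{a^*}\sigma^{jp},\qquad (R_{a'}\sigma^j)^p=R_{a'^*}\sigma^{jp}.$$

In characteristic $p$ we have $\operatorname{Tr}(P^p)=(\operatorname{Tr}P)^p$, because rotation permutes the nonconstant closed paths freely. Since left and right multiplications commute,

$$\langle a^*,a'^*\rangle_{jp}=\langle a,a'\rangle_j^{\,p}.$$

So the rank cannot decrease from $j$ to $jp$. As $p$ has finite order modulo $N$, the two ranks are equal.

Take $jp\equiv1\pmod N$ and a maximal nonsingular minor of $\langle\,,\rangle_j$. We obtain elements $u_i=a^*$ and $u'_l=a'^*$, for $1\le i,l\le\operatorname{rank}G$, with $\det\langle u_i,u'_l\rangle\ne0$. By the second identity in (4.1),

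$$\mathsf L(u_i,\cdot)=0,\qquad \mathsf R(\cdot,u'_l)=0.$$

The first equation proves $\dim\mathcal NG=\operatorname{rank}G$. So the $a_i$ and $\mathsf M$ exist in characteristic zero.

For almost all $p$, the matrix $Y=(\langle a_i,u'_l\rangle)$ is then invertible, and the second equation gives $\dot Y=\mathsf MY$. Apply (K). ∎

For example, in the Rogers–Ramanujan case $\mathcal A$ is the quantum pentagon algebra. If $x$ is a cluster variable, the elements $1$ and $Q^{-1/2}x-1$ give $\mathsf M=\operatorname{diag}(0,-1/5)$.

## 5. A Lefschetz formula

From now on we extend scalars to $\Bbbk$. Let $\mathcal F$ be obtained from $\mathcal A$ by freely adjoining inverses of all $\sigma^s(x^\gamma)$ with $\gamma\in\Gamma^+$. Then $\sigma$ acts on $\mathcal F$, and the map $\mathcal A\to\mathcal F$ factors through $\mathbb T$. Write $[y]$ for the class of $y\in\mathcal F$ modulo the span of all $yy'-y'\sigma(y)$.

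The free $(\mathcal A,\mathcal F)$-bimodule $\mathcal A\otimes\mathcal F$ has right $\mathcal F$-basis $\vartheta_\gamma\otimes1$. A $\sigma$-semilinear map $\Psi$ of type $1$ has the trace $\sum_\gamma[\Psi_{\gamma\gamma}]$. This satisfies $\operatorname{Tr}(P\Psi)=\operatorname{Tr}(\Psi P)$ for right-linear $P$ of type $0$. Bimodule maps between finite free bimodules have type $0$.

**Proposition 8.** *There are finitely many maps $Y_i=\mathsf e_i\circ(\sigma\otimes\sigma\otimes\pi_i)$, acting on bimodules $\mathcal A\otimes\mathcal F\otimes\Bbbk^{m_i}$, such that*

$$[a]=\sum_i(-1)^i\operatorname{Tr}(L_aY_i)\qquad(a\in\mathcal A).$$

*Here $\pi_i$ is a permutation matrix with $\pi_i^N=1$, and $\mathsf e_i$ is an idempotent bimodule map commuting with $\sigma\otimes\sigma\otimes\pi_i$.*

*Proof.* For $\mathbf n\in\mathbb N^{\mathcal V}$, let $\mathcal A_{\mathbf n}$ be spanned by the $\vartheta_\gamma$ with $v(\gamma)\le n_v$ for all $v$. The Rees algebra $\mathcal R=\bigoplus\mathcal A_{\mathbf n}$ has a basis indexed by the lattice points $(\gamma,\mathbf n)$ of a rational polyhedral cone.

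Filter $\mathcal R$ by $\chi(\gamma)+C\sum n_v$, where $\chi\in\mathcal V$ is linear and $C$ is large. By Lemma 5(i) and Gordan's lemma, the associated graded ring is generated by finitely many elements that commute up to scalars. Hence $\mathcal R$ is Noetherian, and so is its iterated skew Laurent extension $\mathcal R\otimes\mathbb T^{\mathrm{op}}$.

Resolve the cyclic graded module $\bigoplus_{\mathbf n}\mathbb T$ by finitely generated graded free modules, and pass to the direct limit over $\mathbf n$. This gives a resolution $F_\bullet\to\mathbb T$ by free $(\mathcal A,\mathbb T)$-bimodules of finite rank. It is the union of exact augmented subcomplexes $F_{\bullet,\mathbf n}$.

A basis vector $\vartheta_\gamma\otimes1$ in a summand generated in degree $\mathbf n^0$ lies in $F_{\bullet,\mathbf n}$ exactly when $n_v\ge[v(\gamma)]_++n_v^0$ for all $v$. Construct a right-linear contracting homotopy inductively on basis vectors, each time choosing a preimage in the smallest such subcomplex. This contraction has type $0$, where the generator of the augmentation term is placed at $\gamma=0$.

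The ring $\mathbb T$ is an Ore localization of $\mathcal A$, and it has a finite Koszul resolution over $\mathbb T\otimes\mathbb T^{\mathrm{op}}$. So it has finite flat dimension over $\mathcal A\otimes\mathbb T^{\mathrm{op}}$. A sufficiently high syzygy of $F_\bullet$ is therefore finitely presented and flat, hence projective.

These resolutions split as complexes of right modules, so they stay exact under $\otimes_{\mathbb T}\mathcal F$. Thus $\mathcal F$ has a finite resolution by finitely generated projectives over $\mathcal E=\mathcal A\otimes\mathcal F^{\mathrm{op}}$. By Schanuel's lemma and averaging, it also has such a resolution $P_\bullet$ over $\mathcal E\rtimes\mathbb Z/N$. Write $P_i$ as the image of an idempotent $\mathsf e_i$ on a free module.

Over $\mathcal E$, the resolutions $P_\bullet$ and $F_\bullet\otimes_{\mathbb T}\mathcal F$ are homotopy equivalent through bimodule maps. So the augmented complex $P_\bullet\to\mathcal F$ also has a right-linear contraction $H$ of type $0$.

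The map $L_a\sigma$ is a chain map. Insert $1=\partial H+H\partial$ and use cyclicity: its alternating trace vanishes. Its trace on the augmentation term is $[a]$. ∎

The entries of $\mathsf e_i$ are finite sums of operators $R_{a'}\otimes y$. Hence there are finitely many $a'_\alpha\in\mathcal A$ and $y_\alpha\in\mathcal F$ such that, for every scalar matrix $P$ of type $0$ on $\mathcal A$,

$$\sum_i(-1)^i\operatorname{Tr}(PY_i)=\sum_\alpha\operatorname{Tr}(PR_{a'_\alpha}\sigma)\,[y_\alpha].\tag{5.1}$$

## 6. The analytic trace

Take the Schrödinger representation $[\hat\gamma,\hat\delta]=\frac{\mathrm i}{2\pi}\omega(\gamma,\delta)$ of $W_{\mathbb R}$. Use a symplectic basis for which the $\hat e_i$, $i\in I$, are among the coordinate functions. Put $E(u)=e^{2\pi\hat u}$ for $u\in W_{\mathbb C}$, so that

$$E(u)E(u')=e^{\pi\mathrm i\omega(u,u')}E(u+u').$$

Let $\hat g$ be a metaplectic operator with $\hat gE(u)\hat g^{-1}=E(gu)$.

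For $\operatorname{Re}b>0$, let $\Phi_b$ be Faddeev's quantum dilogarithm, normalized as in [GK], and put $\varphi_i(x)=\Phi_{b/\sqrt{d_i}}(\sqrt{d_i}\,x)$. We use the following standard properties.

- $\varphi_i$ is holomorphic in $b$ and $x$ for $\operatorname{Im}x<\frac12\operatorname{Re}(b/d_i+1/b)$.
- $|\varphi_i(x)|=1$ for real $b$ and $x$.
- $\varphi_i(x)\to1$ as $\operatorname{Re}x\to-\infty$ in horizontal strips.
- $\varphi_i$ satisfies

$$\varphi_i\Big(x-\frac{\mathrm ih}{2d_i}\Big)=(1+e^{2\pi hx})\,\varphi_i\Big(x+\frac{\mathrm ih}{2d_i}\Big),\qquad h\in\{b,\ d_i/b\},\tag{6.1}$$

$$\varphi_i(x)\varphi_i(-x)=e^{\pi\mathrm id_ix^2}\,e^{\pi\mathrm i(b^2/d_i+d_i/b^2)/12}.\tag{6.2}$$

For $y\in\mathbb R^I$ let $\varphi^y=\prod_i\varphi_i(\hat e_i+y_i)$, and put $U_0=\varphi^0\hat g$.

Let $\phi_0$ be the standard Gaussian, and $\phi_z=E(-\mathrm iz)\phi_0$ for $z\in W_{\mathbb R}$. We represent an operator $P$ by its kernel $P(w,z)=\langle\phi_w,P\phi_z\rangle$. Since $\int|\phi_z\rangle\langle\phi_z|\,dz=1$, kernels compose by integration. Define $\operatorname{Tr}P=\int P(z,z)\,dz$ whenever this converges absolutely.

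Gaussian integration gives, for some $c_0>0$,

$$|\hat g(w,z)|\le Ce^{-c_0|w-gz|^2},\qquad |E(u)(w,z)|\le C_u\,e^{-c_0|w-z|^2+2\pi\omega(\operatorname{Re}u,z)}.\tag{6.3}$$

**Lemma 9.** *Write $w=z-\sum_i([z_i+d_iy_i]_++\eta_i)e_i+r$, with $r$ in the span of the other basis vectors. For every $\Lambda\ge0$,*

$$|\varphi^y(w,z)|\le C\exp\big(-c_0|r|^2-c_0|\eta|-\Lambda|[\eta]_+|\big).$$

*The constants are independent of $y$ and locally uniform in $b$. The constant $c_0$ is independent of $\Lambda$, and can be kept fixed as $b\to0$ with $|\arg b|<\pi/4$.*

*Proof.* Put $\Delta_i=[z_i+d_iy_i]_++\eta_i$. Up to a phase, the kernel is a Gaussian in $r$ times the product of the integrals

$$\int\varphi_i(x+y_i)\,e^{-2\pi(x-\bar x_i)^2-2\pi\mathrm i\Delta_ix}\,dx,\qquad \bar x_i=z_i/d_i+O(|r|).$$

On a line $\operatorname{Im}x=s$ below the poles, (6.2) gives $|\varphi_i(x)|\le Ce^{-2\pi d_is[\operatorname{Re}x]_+}$. Moving the contour to that line bounds the integral by $Ce^{2\pi s\eta_i+O(|r|)}$. Take $s$ small and positive if $\eta_i<0$, and large and negative otherwise. ∎

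Let $\mathcal K_j$ be the space of germs at $b=0$ of kernels that are holomorphic in $b$ for $|\arg b|<\pi/4$ and satisfy

$$|P_b(w,z)|\le C(b)\,e^{-c_1|w-\kappa^jz|+C_1|b||z|}.$$

Here $c_1>0$ and $C_1$ are constants, and $C(b)$ is locally bounded for $b\ne0$. We require the kernels to be fixed by composition with the kernel of the identity.

Since $\kappa$ is Lipschitz, $\mathcal K_j\mathcal K_{j'}\subset\mathcal K_{j+j'}$. Cauchy's estimates show that $d/db$ preserves $\mathcal K_j$. By Lemma 3, the trace converges on $\mathcal K_1$ for small $b$. It commutes with $d/db$, and by Fubini's theorem it is cyclic on products of total degree $1$ modulo $N$.

Set $Q=e^{2\pi\mathrm ib^2}$ and $x^\gamma=E(b\gamma)$. This maps $\mathbb T$ to $\mathcal K_0$, and $U_0\in\mathcal K_1$. For $a\in\mathcal A$, both $a$ and $\sigma a$ are Laurent polynomials, and (6.1) with $h=b$ gives

$$U_0\,a=\sigma(a)\,U_0.$$

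Indeed, for small $b$ the finitely many translations involved stay below the poles.

**Lemma 10.** *There are a rational number $c'$ and a constant $\lambda\ne0$ such that*

$$U=\lambda\,e^{-\pi\mathrm i(c'b^2+cb^{-2})/12}\,U_0$$

*satisfies $U^N=1$.*

*Proof.* Let $b>0$ be small, and let $\gamma$ run through a basis of $W$ contained in $\Gamma^+$. The unitary operator $U_0^N$ commutes with each $E(b\gamma)$ at the level of kernels. The span of the $\phi_z$ is invariant under $E(\mathrm it\gamma)$ for real $t$, so it is a core for $E(b\gamma)$. Hence $U_0^N$ commutes with every $E(\mathrm it\gamma)$, and is scalar by irreducibility.

The operator $e^{\pi\mathrm id_i\hat e_i^2}$ implements $t_i$. Apply (6.2) whenever $\varepsilon_i(s)=-1$. Since $\mathsf C_N=1$, we obtain

$$U_0^N=\text{const}\cdot e^{\pi\mathrm iN(c'b^2+cb^{-2})/12}\prod_{s,i}\varphi_i\big(\widehat{n_i(s)}\big)^{\varepsilon_i(s)},$$

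where the constant is independent of $b$. The last product is therefore scalar. Conjugate it by translations sending every $\hat e_j$ to $\hat e_j-t$. It tends strongly to $1$ as $t\to\infty$, so it equals $1$. ∎

The image of $\sigma^s(x^\gamma)$ is $U^sx^\gamma U^{-s}$ for $\gamma\in\Gamma^+$, which is invertible. So the representation extends to $\mathcal F$, with $Uy=\sigma(y)U$. Define

$$\Omega(y)=\operatorname{Tr}(yU).$$

This germ of a function of $b$ depends only on $[y]$.

**Proposition 11.** *The vector $(\Omega(a_i))_i$ solves $\dot y=\mathsf My$. Every $\Omega(a)$ with $a\in\mathcal A$ is a $\Bbbk$-linear combination of its entries.*

*Proof.* Proposition 8 and (5.1) give

$$\Omega(a)=\sum_\alpha\langle a,a'_\alpha\rangle\,\Omega(y_\alpha).\tag{6.4}$$

This proves the second claim.

To differentiate, we may assume $a=\bar a$. Replace each semilinear map $Y_i$ by its matrix multiplied by $U$. The result is a matrix $Y$ of type $1$ over $\mathcal K_1$ that commutes with $L_a$ and satisfies $Y^{N+1}=Y$. Differentiating this relation gives

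$$\operatorname{Tr}(H\dot Y)=(N+1)\operatorname{Tr}(HY^N\dot Y)$$

for every $H$ of type $0$ over $\mathcal K_0$ commuting with $Y$. Take first $H=L_aY^N$, using $Y^{2N}=Y^N$, and then $H=L_a$. This shows $\operatorname{Tr}(L_a\dot Y)=0$.

So only $\dot L_a$ contributes to the derivative of the formula in Proposition 8. By (5.1),

$$\Omega(a)^{\boldsymbol\cdot}=\sum_\alpha\mathsf L(a,a'_\alpha)\,\Omega(y_\alpha).$$

Now use Proposition 7 and (6.4). ∎

## 7. The Nahm sum as a limit of traces

Let $b$ be arbitrary with $\operatorname{Re}b>0$. For $u=\xi-g\xi$, cyclicity gives

$$T(u):=\operatorname{Tr}(E(u)\hat g)=T(0)\,e^{\pi\mathrm i\omega(\xi,g\xi)}.\tag{7.1}$$

Here $T(0)\ne0$, since it is a convergent Gaussian integral. Put

$$\mathcal Z(u,y)=\operatorname{Tr}\big(E(u)\varphi^y\hat g\big),$$

regarded as an integral of a product of three kernels.

Suppose $\operatorname{Re}\mu(u)\ge0$ and $y\le0$. Then $[z_i+d_iy_i]_+=\theta_iz_i$ for some $\theta_i\in[0,1]$. Combine (6.3), Lemma 9 with $\Lambda$ large, and Lemma 3. The weight $e^{2\pi\omega(\operatorname{Re}u,z)}$ is absorbed, and the integrand decays exponentially in all variables. The bound is uniform in $y\le0$ and locally uniform in $u$ and $b$.

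So $\mathcal Z$ is holomorphic in $b$, and in $u$ near the tube $\operatorname{Re}\mu(u)\ge0$. By dominated convergence,

$$\mathcal Z(u,y)\to T(u)\qquad\text{as all }y_i\to-\infty.$$

The same estimate holds for each fixed real $y$. It also holds when $E(u)$ is split into several factors, which justifies the cyclic moves below.

For imaginary $u$, write $E(u)$ as a multiple of $E(\xi)E(-g\xi)$ and move $E(\xi)$ around the trace. This gives

$$\mathcal Z(u,y)/T(u)=\mathcal Z\big(0,\,y-\mathrm iD^{-1}\zeta(u)\big)/T(0).$$

By analytic continuation, there is a function $G$, holomorphic near $\mathcal D=\{\zeta:C_-\operatorname{Re}\zeta\ge0\}$, such that

$$\mathcal Z(u,y)=T(u)\,G\big(\zeta(u)+\mathrm iDy\big),\qquad \lim_{y\to-\infty}G(\zeta+\mathrm iDy)=1.\tag{7.2}$$

**Lemma 12.** *For $h\in\{b,d_i/b\}$, and whenever all three arguments lie in $\mathcal D$,*

$$G(\zeta)=G(\zeta-h\mathbf 1_i)+e^{\pi\mathrm ih(hA_{ii}-2\zeta_i)/d_i}\,G(\zeta-hA\mathbf 1_i).$$

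*Proof.* The operator $E(hf_i)$ translates $\hat e_i$ by $-\mathrm ih/d_i$, away from the poles. So (6.1) gives

$$E(hf_i)\,\varphi^0=\varphi^0\big(E(hf_i)+E(hf_i+he_i)\big).$$

Multiply by $E(u)$ on the left and by $\hat g$ on the right, choosing $u$ with $\zeta(u+hf_i)=\zeta$. Take traces, and move the last exponentials through $\hat g$ to the front.

By (3.3), $\zeta(g^{-1}\gamma)=\zeta(\gamma)-(\gamma_l)_{l\in I}$. This gives the three stated arguments. The first two terms have the same Gaussian factor. By (7.1) and (3.3), the relative factor of the third is

$$\frac{\operatorname{Tr}(E(u)E(hf_i+he_i)\hat g)}{\operatorname{Tr}(E(u)E(hf_i)\hat g)}=\exp\frac{\pi\mathrm i}{d_i}\Big(h^2-2h\zeta_i-h^2(1-A_{ii})\Big).\qquad∎$$

Fix $\tau\in\mathbb H$. Let $b^2=1/\tau$, $\tilde q=e^{-2\pi\mathrm i/\tau}$ and $F(k)=G(bk)$. Lemma 12 becomes

$$F(k)=F(k-\mathbf 1_i)+\tilde q^{\,(k_i-A_{ii}/2)/d_i}F(k-A\mathbf 1_i),\tag{7.3}$$

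$$F(k)=F(k-\tau d_i\mathbf 1_i)+q^{d_iA_{ii}/2}e^{-2\pi\mathrm ik_i}F(k-\tau d_iA\mathbf 1_i).\tag{7.4}$$

The geometric series for $C_-^{-1}$ shows that it is nonnegative, with diagonal entries at least $\frac12$. Choose $k^*\in\mathbb N^I$ with $C_-k^*>0$.

**Proposition 13.** *For every $k\in\mathbb C^I$,*

$$\lim_{j\to\infty}F(k+jk^*)=\sum_{n\in\mathbb N^I}\frac{q^{n^TADn/2}\,e^{-2\pi\mathrm in\cdot k}}{\prod_i(q^{d_i};q^{d_i})_{n_i}}.$$

*Proof.* We may assume $bk\in\mathcal D$. Put $a(m)=F(k+C_-^{-1}m)$ for $m\in\mathbb N^I$, and let $K=\max_i|\tilde q^{(k_i-A_{ii}/2)/d_i}|$. If $m_i\ge2$, then $m-C_\pm\mathbf 1_i\in\mathbb N^I$, and (7.3) gives

$$|a(m)-a(m-C_-\mathbf 1_i)|\le K|\tilde q|^{m_i/2d_i}\,|a(m-C_+\mathbf 1_i)|.\tag{7.5}$$

Take $\mathbf w$ integral. Both shifts lower $\mathbf w\cdot m$ by at least $1$. Choosing $i$ with $m_i$ maximal and inducting on $\mathbf w\cdot m$, we get, for some $c_1>0$,

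$$\sup_m|a(m)|\le\max_{m\in\{0,1\}^I}|a(m)|\ \prod_{s\ge1}(1+Ke^{-c_1s}).$$

By (7.5) again, there is a $j_0$ independent of $k$ such that, for $j\ge j_0$,

$$F(k+(j+1)k^*)-F(k+jk^*)=O\big(Ke^{-c_2j}\sup|a|\big)\tag{7.6}$$

with $c_2>0$. So the limit $F_\infty$ exists locally uniformly and is entire. It is $\mathbb Z^I$-periodic by (7.5), and it satisfies (7.4).

Write $F_\infty=\sum_n\alpha_ne^{-2\pi\mathrm in\cdot k}$. Equation (7.4) says

$$(1-q^{d_in_i})\,\alpha_n=q^{(n-\mathbf 1_i)^TAD\mathbf 1_i+d_iA_{ii}/2}\,\alpha_{n-\mathbf 1_i}.$$

Hence $\alpha_n=0$ unless $n\ge0$, and $F_\infty$ is $\alpha_0$ times the stated series.

To find $\alpha_0$, take $k_i=-\mathrm itd_i/b$ and let $t\to+\infty$. Then $e^{-2\pi\mathrm ik_i}\to0$, so $F_\infty(k)\to\alpha_0$. Also $K\to0$, and each $a(m)\to1$ by (7.2). Now (7.6) gives $F_\infty(k)\to1$. Thus $\alpha_0=1$. ∎

## 8. Proof of Theorem 2

Let $m\in\mathbb N^I$ and $\gamma=\sum m_if_i$. Then $x^\gamma\in\mathcal A$. By Lemma 10, (7.1) and (7.2),

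$$\Omega(x^\gamma)=\lambda\,T(0)\,e^{2\pi\mathrm ir_mb^2}\,e^{-\pi\mathrm ic/(12b^2)}\,G(bC_-^{-1}m),$$

where the $r_m$ are rational numbers with bounded denominators. The right side is holomorphic for $\operatorname{Re}b>0$.

Continue Proposition 11 analytically into the region $\operatorname{Im}b^2\ll0$, where $Q$ is near $\infty$. By Proposition 7, all solutions of $\dot y=\mathsf My$ have a common integer period in $b^2$ there. So there is an integer $N_1\ge1$, **independent of $m$**, such that $q^{-c/24}F(C_-^{-1}m)$ is invariant under $1/\tau\mapsto1/\tau+N_1$. By holomorphy this holds on all of $\mathbb H$.

Apply Proposition 13 with $k\in C_-^{-1}\mathbb Z^I$. The invariance passes to the limit. The functions $n\mapsto e^{-2\pi\mathrm in\cdot k}$ run through all characters of $\mathbb Z^I/C_-^T\mathbb Z^I$. Hence each $q^{-c/24}f_{\mathfrak s}$ is invariant under $\tau\mapsto\tau/(N_1\tau+1)$. The following criterion completes the proof.

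**Proposition 14.** *Let $f\in\mathbb Z((q^{1/N_0}))$ be holomorphic on $\mathbb H$ and invariant under $\tau\mapsto\tau/(N_1\tau+1)$ for some $N_1\ge1$. Then $f$ is modular.*

*Proof.* Replacing $f(\tau)$ by $f(N_0\tau)$, and changing $N_1$, we may assume $N_0=1$. Let $x=q^{1/2}-8q+\cdots$ be one sixteenth of the modular lambda function. Then $\mathbb Z[[x]]=\mathbb Z[[q^{1/2}]]$, so $F=x^lf\in\mathbb Z[[x]]$ for large $l$. Both $x$ and $F$ are invariant under

$$\Delta=\Big\langle\begin{pmatrix}1&2\\0&1\end{pmatrix},\begin{pmatrix}1&0\\2N_1&1\end{pmatrix}\Big\rangle\subset\Gamma(2).$$

They are therefore holomorphic on the noncompact Riemann surface $S=(\Delta\backslash\mathbb H)\cup\{\infty\}$.

Consider the natural map from the unit disc, with coordinate $q^{1/2}$, to $S$. It is not injective, but its fibre over $\infty$ is a single point. So it is not a covering.

Let $\pi:\{|z|<\varrho\}\to S$, with $\varrho\le\infty$, be the universal covering, normalized by $\pi(0)=\infty$ and $(x\circ\pi)'(0)=1$. The lift of the natural map has derivative $1$ at the origin and is not an isomorphism. Schwarz's lemma gives $\varrho>1$.

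Apply (A) with $\psi(z)=x(\pi(\varrho'z))$, where $1<\varrho'<\varrho$. It shows that $F$ is algebraic over $\mathbb Q(x)$. Hence $F$ has a finite $\Gamma(2)$-orbit and is meromorphic at the cusps. By (U), $F$ is invariant under a congruence subgroup, and so is $f$. ∎

This proves Theorems 2 and 1.
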